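# Exactness of the Ohta–Jasnow–Kawasaki theory of phase ordering in high dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

The Allen–Cahn equation with random initial data is the standard model for the growth of ordered domains after a quench. Its correlation functions are usually computed from the theory of Ohta, Jasnow, and Kawasaki (OJK, 1982), which postulates that the solution is a pointwise function of a Gaussian field. Liu and Mazenko (1992) and Bray and Humayun (1993) proposed that this uncontrolled approximation becomes exact as the dimension $d$ tends to infinity.

We prove this for Bargmann–Fock initial data of arbitrary amplitude, letting $d\to\infty$ with $t/d$ fixed and then $t/d\to\infty$:

1. We show that the solution is asymptotically a function of a single Gaussian field, and we identify both the function and the covariance of the field.
2. We derive the $t^{1/2}$ growth law, the OJK arcsine scaling function, and the autocorrelation exponent $d/2$ to leading order.

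The proof is not perturbative. It shows that the gradient of the solution with respect to the initial noise has bounded angular momentum, and then uses hypercontractivity to rule out intermittency.

## 1 Introduction

A ferromagnet or an alloy that is cooled abruptly below its critical temperature breaks into domains of the competing phases, which then slowly grow. Experiments and simulations indicate that this process is self-similar:

> *At late times, the law of the domain pattern does not depend on time, provided lengths are measured in units of the typical domain size.*

For a non-conserved order parameter, the standard model [Bra94] is the Allen–Cahn equation
$$\partial_t\phi=\Delta\phi+\phi-\phi^3,\qquad x\in\mathbb R^d, \tag{1.1}$$
started from a centered Gaussian field with short-range correlations. We address three questions about its solution:

1. **Gaussianity:** Is $\phi(t,\cdot)$ a pointwise function of a Gaussian field?
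2. **Scaling:** How fast do the domains grow, and what is their correlation function?
3. **Memory:** How fast does the solution decorrelate from its past?

### 1.1 Gaussian closure and the large-$d$ conjecture

Ohta, Jasnow, and Kawasaki [OJK82] write $\phi$ as the sign of a smooth auxiliary field, and replace the nonlinear equation for that field by a heat equation. The auxiliary field is then Gaussian. Up to a factor $1-1/d$ in the diffusion constant, this predicts
$$\mathbb E\,\phi(t,0)\phi(t',x)\approx\frac2\pi\arcsin\left[\Big(\frac{4tt'}{(t+t')^2}\Big)^{d/4}e^{-|x|^2/4(t+t')}\right]. \tag{1.2}$$
In particular, domains have size $\sqrt t$. For $t\gg t'$ the autocorrelation decays like $(\sqrt t)^{-\lambda}$, with Fisher–Huse exponent [FH88] equal to $\lambda=d/2$.

The equal-time prediction fits the data well, but the Gaussian assumption is uncontrolled [DZ94], and simulations in low dimension show deviations from it [YOS94]. Liu and Mazenko [LM92] and Bray and Humayun [BH93] proposed that the theory becomes exact as $d\to\infty$. To our knowledge, all the evidence for this conjecture has been formal.

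### 1.2 Our contributions: A derivation of the Gaussian closure

Let $\xi$ be white noise on $\mathbb R^d$. Write $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$ and $g_t=G_t/\|G_t\|_{L^2}$. Fix any $\beta,\tau_0>0$. We start (1.1) at time $t_0=\tau_0d$ from the *Bargmann–Fock field*
$$\phi(t_0,\cdot)=\beta\,g_{t_0}*\xi, \tag{1.3}$$
whose covariance is $\beta^2e^{-|x|^2/8t_0}$.

The field $g_t*\xi$ has typical squared wavenumber $\kappa(t)=d/4t$, while interfaces have width of order one. Times of order $d$ are therefore the natural ones, and interfaces become sharp as $t/d\to\infty$. After rescaling space by $\sqrt d$, our setting is the equation $\partial_t\phi=d^{-1}\Delta\phi+\phi-\phi^3$ with an initial covariance that does not depend on $d$.

Let $\tau_*\ge1/4$ be the largest root of $\tau-\tau_0=\frac14\log(\tau/\tau_0)$. If $\tau_0\ge1/4$, then $\tau_*=\tau_0$. Otherwise the linearized solution first decays, and $\tau_*d$ is the time at which it regains its initial size.

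#### 1.2.1 The auxiliary field

For $0<\kappa<1$, let $F_\kappa$ be the unique odd solution of
$$\kappa\,(F''-zF')+F-F^3=0 \tag{1.4}$$
with $0<F\le1$ on $(0,\infty)$ and finite Gaussian Dirichlet energy (Lemma 6.2).

**Theorem 1.1 (Gaussian closure).** *Fix $\tau>\tau_*$, and let $t=\tau d$ and $\kappa=1/4\tau$. There is a deterministic unit vector $q_t\in L^2(\mathbb R^d)$ such that the Gaussian field $v_t=q_t*\xi$ satisfies, as $d\to\infty$,*
$$\mathbb E\,|\phi(t,x)-F_\kappa(v_t(x))|^2\to0,\qquad \sup_x\big|\mathbb E\,v_t(0)v_t(x)-e^{-|x|^2/8t}\big|\to0 .$$
*Moreover, $F_\kappa\to\operatorname{sign}$ in Gaussian $L^2$ as $\tau\to\infty$.*

#### 1.2.2 The scaling function and the autocorrelation exponent

**Theorem 1.2 (OJK correlations).** *For every $r\ge0$, with $t=\tau d$,*
$$\lim_{\tau\to\infty}\lim_{d\to\infty}\mathbb E\,\phi(t,0)\,\phi(t,r\sqrt t\,e_1)=\frac2\pi\arcsin e^{-r^2/8}.$$
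*For fixed $\tau,\tau'>\tau_*$, with $t=\tau d$ and $t'=\tau'd$,*
$$\mathbb E\,\phi(t,0)\phi(t',0)=\Big(\frac{4tt'}{(t+t')^2}\Big)^{d/4}e^{O(d^{3/4})}.$$

The second formula gives $\lambda/d\to1/2$ in the same order of limits. We make no claim about $t\to\infty$ at fixed $d$.

#### 1.2.3 The method

A function of $g_t*\xi$ can solve (1.1) up to an error of order $d^{-1/2}$. However, long-wavelength errors are amplified exponentially in $t-t_0$. A stability argument therefore stops at $t-t_0\approx\log d$, before the domains have grown at all.

We instead study the gradient of the solution with respect to $\xi$. It is the partition function of a directed polymer whose potential is generated by the solution itself. The main difficulty is to exclude rare regions in which this gradient is very large. We assume that it exceeds its mean by at most a factor $d^A$, and recover this bound in three steps.

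1. Confining two paths near each other costs more entropy than the potential can repay. Hence smoothed partition functions concentrate.
2. Concentration and rotation invariance force the gradient to lie, up to a small error, in spherical harmonics of bounded degree.
3. Functions of such harmonics at distant points decouple *at a rate independent of $A$*. Hypercontractivity then gives a polynomial bound whose exponent does not depend on $A$.

We next show that the direction of the gradient is asymptotically deterministic. This reduces (1.1) to an equation in one variable.

### 1.3 Related work

**Formal expansions.** Emmott [Emm98] found that the first correction to (1.2) is of order $d^{-2}$. Mazenko [Maz99] developed a different expansion, whose corrections to the exponents vanish at large $d$. Neither expansion is controlled.

**Random data in fixed dimension.** The closest rigorous result is due to Hairer, Lê, and Rosati [HLR23]. They show that rapidly mixing Gaussian data of moderate amplitude generate fronts along the nodal set of the Bargmann–Fock field, which then move by mean curvature. This makes (1.3) a natural initial condition, but does not determine the statistics of the later coarsening. Gaussian limits are also known when the nonlinearity is weak or irrelevant at large scales [GRZ25, CD25, PY26]. No domains form in those regimes.

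**Techniques.** Castillo and Dunlap [CD25] introduced the use of the linearized equation to control the Malliavin derivative in this setting. Piernot and Ying [PY26] combined it with the Feynman–Kac formula. Two-replica estimates are standard for polymers [Com17]. The multiplicity argument in Lemma 3.6 is that of Sarnak and Xue [SX91], and the use of gradients of low complexity is in the spirit of [CD16]. Section 5 is an approximate, parabolic analogue of the one-dimensional symmetry theorem of Cesaroni, Novaga, and Valdinoci [CNV12].

### 1.4 Organization of the paper

Section 2 sets up the response kernel and the Gaussian tools. Section 3 bounds the moments of the kernel, Section 4 computes its mean, and Section 5 shows that its direction is deterministic. Section 6 proves the main theorems. Appendix A contains the proofs of auxiliary lemmas.

## 2 Preliminaries

### 2.1 Notation and truncation

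Fix $\tau_1>\tau_*$ and work up to time $T=\tau_1d$, with $d$ large. Constants $c,C>0$ may depend on $\beta,\tau_0,\tau_1$ and on parameters declared fixed. They never depend on $d$ or on the points and times involved. We write $H=L^2(\mathbb R^d)$ with norm $\|\cdot\|$, and $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. The Malliavin derivative is $D$. We use the Gaussian Poincaré inequality, covariance formula, and hypercontractivity as in [NP12].

We first truncate the nonlinearity. Let $M'=M-M^3$ with $M(t_0)=d$, and put $\bar M=\max(M,2)$. Choose a smooth, odd, nondecreasing $\chi$ with bounded derivatives and $\chi(z)=z^3$ on $[-1,1]$. Set $f_t(z)=z-\bar M^3\chi(z/\bar M)$, and let $u$ solve
$$\partial_tu=\Delta u+f_t(u)$$
with data (1.3).

If the data are clipped to $[-d,d]$, the two equations have the same solution. Both nonlinearities have derivative at most $1$, so comparison gives
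$$\|u(t,x)-\phi(t,x)\|_2\le e^{-cd^2}. \tag{2.1}$$
Comparison also gives $|\phi(t,x)|\le(1-e^{-2(t-t_0)})^{-1/2}$ and $\|u(t,x)\|_2\le C$.

Let $V=f_t'(u)$ for $t\ge t_0$, and $V=0$ earlier. We have $\int_{t_0}^{t_0+1}M^2\le1+\log d$, and $\bar M=2$ after time $t_0+1$. Hence $|f_t''|\le Cd$, and there is a constant $b\ge1$ such that
$$\int_I\sup_x|V(s,x)|\,ds\le b|I|\quad\text{if }|I|\ge\log d\ \text{ or }\ I\subset[t_0+1,\infty). \tag{2.2}$$

### 2.2 The response kernel

The fundamental solution of $\partial_t-\Delta-V$ is
$$S_{t,s}(x,y)=G_{t-s}(x-y)\,\mathsf E\exp\int_s^tV(\sigma,X_\sigma)\,d\sigma ,$$
where $\mathsf E$ averages over a Brownian bridge from $(s,y)$ to $(t,x)$. Define
$$K_t(x,y)=\beta\|G_{t_0}\|^{-1}S_{t,0}(x,y),\qquad K_t(x)=K_t(x,\cdot)\in H .$$
Differentiating the equation shows that $K_t(x)=Du(t,x)$ for $t\ge t_0$. We write
$$\bar S_{t,s}=\mathbb ES_{t,s}(0,\cdot),\quad m_t=\mathbb EK_t(0),\quad \alpha_t=\|m_t\|,\quad q_t=\frac{m_t}{\alpha_t},\quad W_t(x,y)=\frac{K_t(x,y)}{m_t(y-x)} .$$
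The functions $\bar S_{t,s}$ and $m_t$ are radial. Since $m_t$ is the first-chaos kernel of $u(t,0)$, we have $\alpha_t\le C$ for $t\ge t_0$.

**Definition 2.1 (Profiles).** A *profile* is a convolution $w$ of $G_{t_0/2}$ with a positive measure such that, for some $t\in[t_0/2,T]$,
$$e^{-Cd}g_t\le w\le e^{Cd}g_t . \tag{2.3}$$
Its correlation function is $R_w(x)=\langle w,w(\cdot-x)\rangle/\|w\|^2$.

By (2.2), $m_t$ and every realization of $K_t(0)$ are profiles. By (2.3), for any fixed $C'$, the part of a profile outside a ball of radius $\Lambda d$ has norm at most $e^{-C'd}$ when $\Lambda$ is large. Fix $\Lambda_0$ for which this norm is at most $e^{-d}\min(1,\alpha_t)$.

Let $\Omega(z)=\mathbb Ee^{iz\theta_1}$, with $\theta$ uniform on the unit sphere. Classical facts on Bessel functions [Wat44, Chapter XV] give
$$\Omega(z)=\Gamma(\tfrac d2)(2/z)^{d/2-1}J_{d/2-1}(z)=\prod_i\Big(1-\frac{z^2}{j_i^2}\Big),\qquad \sum_ij_i^{-2}=\frac1{2d},\qquad j_i>\frac d2-1 . \tag{2.4}$$
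Use the product for $0\le z\le d/2-1$, and $|J_{d/2-1}|\le1$ for larger $z$. This yields
$$|\Omega(z)|\le e^{-z^2/2d}+e^{-cd},\qquad \Omega(z)=(1+o(1))e^{-z^2/2d}\ \text{ for }z=o(d^{3/4}). \tag{2.5}$$

**Lemma 2.2.** *There are constants $0<c_1<C_1$ such that every profile $w$ has the following properties.*

1. *The part of $\hat w$ outside the band $c_1\le|k|^2\le C_1$ has norm at most $e^{-d}\min(1,\|w\|)$, even after multiplication by $1+|k|^2$.*
2. *The function $\psi=\log(w/g_t)$ satisfies $\nabla^2\psi\succeq-C/d$ and $|\nabla\psi|\le C$.*
3. *If $w$ is radial, then $0\le R_w(x)\le e^{-c|x|^2/d}+e^{-cd}$. For $|x|^2\le d^{1.1}$,*
$$R_w(x)=(1+o(1))\int_{c_1\le|k|^2\le C_1}e^{-|k|^2|x|^2/2d}\,\frac{|\hat w(k)|^2}{\|w\|^2}\,dk .$$
4. *For fixed $\Lambda$, if $|y|\le\Lambda d$ and $h\le\sqrt d$, then $(G_h*w^2)(y)\le Ce^{Ch}(G_h*w)(y)^2$.*

### 2.3 Concentration and local random variables

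We will often use the following volume bound:
$$\text{under }\mathcal N(z,aI_d),\text{ every ball of squared radius }\delta ad\text{ has probability at most }(e\delta)^{d/2}. \tag{2.6}$$

**Lemma 2.3.** *Let $Q$ be an orthogonal projection of $H$, and suppose $|Y|+\|DY\|\le e^{Cd}$. If $\varepsilon\ge e^{-d}$ and $\mathbb P(\|QDY\|>\varepsilon)\le\eta$, then*
$$\mathbb P\big(|Y-\mathbb E[Y\mid(I-Q)\xi]|>3d^2\varepsilon\big)\le e^{C'd}(\eta+e^{-d^3}).$$

**Definition 2.4 (Local variables).** Fix $n\in\mathbb N$. Let $P_0$ project onto the functions with Fourier support in $\{|k|^2\ge c_1\}$ and with no spherical harmonics of degree greater than $n$. Let $P_x$ be its conjugate by translation to $x$, and put $Q_x=I-P_x$. A random variable is *local at $x$* if it is a function of $P_x\xi$.

Spatial averages of local variables are hypercontractive. It is essential that the rate $c_2$ below does not depend on $n$.

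**Lemma 2.5.** *Let $1\le h\le\sqrt d$, and let $\mu$ be a probability measure with density at most $e^{Cd}G_h$. Let $Y(x)$ be local at $x$, with $|Y(x)|\le e^{Cd}$. There are constants $C_n$ and $c_2\in(0,1]$, with $c_2$ independent of $n$, for which the following holds. Put $\varrho=C_ne^{-c_2h}$. For even $p\le2d^3$ with $p^2\varrho\le1$,*
$$\Big\|\int Y\,d\mu\Big\|_p\le\sup_x\|Y(x)\|_{1+p^2\varrho}+e^{-d}, \tag{2.7}$$
$$\Big\|\int(Y-\mathbb EY)\,d\mu\Big\|_p\le\big(p\sqrt\varrho+2e^{-d/p}\big)\sup_x\|Y(x)\|_p . \tag{2.8}$$

Lemmas 2.2, 2.3, and 2.5 are proved in Appendix A.

## 3 Absence of Intermittency

The main result of this section compares the response kernel with its mean, up to constants independent of the dimension.

**Theorem 3.1.** *Fix $\Lambda$ and $p$. For $t\in[t_0+\sqrt d,T]$ and $|x-y|\le\Lambda d$,*
$$\|W_t(x,y)\|_p+\|1/W_t(x,y)\|_p\le C .$$

We first prove a polynomial bound by induction on time. The constant $A$ will be chosen in Section 3.3.

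**Assumption 3.2 ($\mathsf H(t,\eta)$).** We have $e^{-d^3}\le\eta\le e^{-d^3/2}$, and
$$\mathbb P\big(W_s(0,y)>d^A\big)\le\eta\qquad\text{for all }s\in[t_0/2,t],\ |y|\le\Lambda_0d .$$

Sections 3.1 and 3.2 assume $\mathsf H(t,\eta)$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{Cd}\eta$. Here $C$ is independent of $t$, $\eta$, and the points involved.

Such estimates can be integrated. Suppose that the events $E_i$ hold w.o.p., and that $0\le Y_i\le B_i$ with $B_i$ deterministic. For a deterministic measure $\mu$ and any fixed $C'$, Markov's inequality gives
$$\int Y_i\mathbf 1_{E_i^c}\,d\mu(i)\le e^{-C'd}\int B_i\,d\mu(i)\quad\text{w.o.p.} \tag{3.1}$$
Our deterministic bounds, such as (2.3), lose only a factor $e^{Cd}$. Thus exceptional parameters are negligible, even for a random measure with density at most $e^{Cd}$ with respect to $\mu$.

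### 3.1 Delocalization of the polymer

**Lemma 3.3.** *Let $1\le r\le\sqrt d$ and $I\subset[t_0,t]$. Suppose that, under a deterministic path law $\mathsf P$, each $X_\sigma$ with $\sigma\in I$ is Gaussian with covariance $a_\sigma I_d$ and $a_\sigma\ge r$. Then w.o.p. every probability measure $\mathsf Q\le e^{Cd}\mathsf P$ satisfies*
$$\int_I\|\mathsf E_{\mathsf Q}K_\sigma(X_\sigma)\|\,d\sigma\le Cd^{A+1}e^{-cr}.$$

*Proof.* By $\mathsf H(t,\eta)$ and (3.1), the excess $(K_\sigma(x)-d^Am_\sigma(\cdot-x))_+$ has norm at most $2e^{-d}$ w.o.p. By (3.1) again, its total contribution is at most $Cde^{-d}$.

For the main term, let $X,X'$ be independent with law $\mathsf Q$. Lemma 2.2(3) and (2.6) give
$$\|\mathsf E_{\mathsf Q}m_\sigma(\cdot-X_\sigma)\|^2=\alpha_\sigma^2\,\mathsf E_{\mathsf Q\otimes\mathsf Q}R_{m_\sigma}(X_\sigma-X'_\sigma)\le C\big(e^{-c\delta r}+e^{-cd}+e^{Cd}(e\delta)^{d/2}\big).$$
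Take $\delta$ to be a small constant. ∎

**Lemma 3.4.** *Let $X^1,X^2$ be paths satisfying the hypothesis of Lemma 3.3 on intervals $I_1,I_2$, possibly empty. Let $\omega\in[e^{-d},e^d]$ depend only on the paths, and set*
$$Z=\mathsf E\Big[\omega\exp\sum_j\int_{I_j}V(\sigma,X^j_\sigma)\,d\sigma\Big].$$
*Then w.o.p. $|Z/\mathbb EZ-1|\le d^{A+5}e^{-cr}$, provided the right side is at most $1$.*

*Proof.* Let $\mathsf Q$ be the path law tilted by the integrand. Its density is at most $e^{Cd}$, and
$$D\log Z=\sum_j\int_{I_j}\mathsf E_{\mathsf Q}\big[f_\sigma''(u(\sigma,X_\sigma^j))K_\sigma(X^j_\sigma)\big]\,d\sigma .$$
This has norm at most $e^{Cd}$ always. Since $K\ge0$, Lemma 3.3 bounds it by $Cd^{A+2}e^{-cr}$ w.o.p. Lemma 2.3 with $Q=I$ gives $|\log Z-\mathbb E\log Z|\le Cd^{A+4}e^{-cr}$ w.o.p. As $|\log Z|\le Cd$, the exceptional event is negligible in $\mathbb EZ$. ∎

**Corollary 3.5.** *There is $A'=A'(A)$ such that, for all $0\le s'<s\le t$ and all $x,y$, w.o.p.*
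$$d^{-A'}\le S_{s,s'}(x,y)/\bar S_{s,s'}(y-x)\le d^{A'} .$$

*Proof.* Take $r=C(A+6)\log d$, and delete the potential within time $r$ of the two ends of the bridge. This changes $S$ by a factor at most $e^{2br}$. At each remaining time, the bridge has variance $2(\sigma-s')(s-\sigma)/(s-s')\ge r$. Apply Lemma 3.4. ∎

### 3.2 Main structural lemma: Bounded angular momentum

**Lemma 3.6.** *For every $B$ there is $n=n(A,B)$ with the following property. For $\sigma\in[t_0,t]$ and $0<h\le B\log d$, w.o.p. every function $\rho$ satisfies*
$$\Big\|Q_0\int\rho(x)K_\sigma(x)G_h(x)\,dx\Big\|\le d^{-B}\|\rho\|_{L^2(G_h)} .$$

*Proof.* Let $r=B'\log d$, with $B'\ge1$ to be chosen, and let $s=\sigma-r$. In this proof, $\lesssim$ hides a power of $d$ whose exponent depends only on $A$. Write $S=S_{\sigma,s}$, and define
$$\mathfrak m=\int\bar S,\qquad \nu=\mathfrak m^{-1}G_h*\bar S,\qquad \Sigma=\int K_s(z)\otimes K_s(z)\,\nu(z)\,dz .$$
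The probability density $\nu$ is radial and lies between $e^{\pm2br}G_{h+r}$.

*Step 1: Reduction to $\Sigma$.* For a unit vector $\psi\in H$, Cauchy–Schwarz gives
$$\langle K_\sigma(x),\psi\rangle^2\le\int\frac{S(x,z)^2}{\bar S(z-x)}\,dz\cdot\int\bar S(z-x)\langle K_s(z),\psi\rangle^2\,dz .$$
The first factor is $\lesssim\mathfrak m$ w.o.p., by Corollary 3.5 and (3.1). Hence, w.o.p., simultaneously for all unit $\psi$,
$$\int\langle K_\sigma(x),\psi\rangle^2G_h(x)\,dx\lesssim\mathfrak m^2\langle\Sigma\psi,\psi\rangle+e^{-d}.$$
It suffices to make $\mathfrak m^2\|Q_0\Sigma Q_0\|$ smaller than any prescribed negative power of $d$.

*Step 2: The fluctuation of $\Sigma$.* Up to a deterministic factor, the kernel $\Sigma(y,y')$ has the form in Lemma 3.4. Sample $z$ from the Gaussian density proportional to $G_{h+r}(z)G_s(z-y)G_s(z-y')$. Join $(s,z)$ by bridges to $(0,y)$ and $(0,y')$, and take $\omega=\nu(z)/G_{h+r}(z)$.

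The point $z$ has variance at least $r$ per coordinate. So each path has variance at least $(t_0/T)^2r$ on $[t_0,s]$. Lemma 3.4 and (3.1) give, w.o.p.,
$$\|\Sigma-\mathbb E\Sigma\|_{\rm HS}\lesssim e^{-cr}\|\mathbb E\Sigma\|_{\rm HS},$$
with $c$ independent of $B'$.

Let $R=R_{m_s}(z-z')$, for independent $z,z'\sim\nu$. Corollary 3.5 gives the pointwise bounds
$$\mathbb E\Sigma(y,y')\lesssim\int m_s(y-z)m_s(y'-z)\nu(z)\,dz,\qquad \bar S*m_s\lesssim m_\sigma .$$
Taking norms, we obtain
$$\|\mathbb E\Sigma\|_{\rm HS}\lesssim\alpha_s^2(\mathsf ER^2)^{1/2},\qquad \mathfrak m^2\alpha_s^2\,\mathsf ER=\|G_h*\bar S*m_s\|^2\lesssim\alpha_\sigma^2\le C. \tag{3.2}$$

Outside probability $e^{-c\sqrt d}$, we have $|z-z'|^2=4d(h+r)(1+O(d^{-1/4}))$. On this shell, Lemma 2.2(3) shows that $R$ is constant up to a factor $1+o(1)$ and is at least $e^{-C(h+r)}$. Thus $(\mathsf ER^2)^{1/2}\le2\mathsf ER$, and
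$$\mathfrak m^2\|\Sigma-\mathbb E\Sigma\|_{\rm HS}\lesssim e^{-cr}.$$
We now fix $B'$ large enough.

*Step 3: The mean of $\Sigma$.* The positive operator $\mathfrak m^2\mathbb E\Sigma$ commutes with rotations. Its trace is $\lesssim\mathfrak m^2\alpha_s^2$, which is at most a fixed power of $d$ by (3.2) and the lower bound on $\mathsf ER$.

On the span of the harmonics of degree greater than $n$, each eigenspace is a representation of $O(d)$ of dimension at least $\binom d{n+1}$. The operator norm there is at most the trace divided by $\binom d{n+1}$. This is as small as required when $n$ is a large constant. Frequencies $|k|^2<c_1$ contribute an exponentially small amount, by Lemma 2.2(1). ∎

**Lemma 3.7.** *For every $\Lambda$ there is $n=n(A,\Lambda)$ such that, for $s\in[t_0/2,t]$ and $|x-y|\le\Lambda d$, w.o.p.*
$$\|Q_xDW_s(x,y)\|\le d^{-4}\qquad\text{and}\qquad|W_s(x,y)-W^{\rm loc}_s(x,y)|\le1/d,$$
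*where $W_s^{\rm loc}(x,y)=\mathbb E[W_s(x,y)\mid P_x\xi]$.*

*Proof.* We may assume $x=0$ and $s>t_0$. Duhamel's formula gives
$$DK_s(0,y)=\int_{t_0}^s\!\!\int S_{s,\sigma}(0,z)\,f_\sigma''(u(\sigma,z))\,K_\sigma(z,y)\,K_\sigma(z)\,dz\,d\sigma .$$
Split the integral at $\sigma=s-r$, where $r$ is a large multiple of $\log d$.

For $\sigma\le s-r$, the inner integral is $K_s(0,y)\,\mathsf E_{\mathsf Q}[f''_\sigma K_\sigma(X_\sigma)]$, where $\mathsf Q$ is the tilted bridge. By Lemma 3.3 and Corollary 3.5, these times contribute at most $d^{-5}m_s(y)$ in norm, w.o.p.

For $h=s-\sigma<r$, the inner integral has the form in Lemma 3.6, with $|\rho(z)|\le Cde^{br}K_\sigma(z,y)$. Corollary 3.5, Lemma 2.2(4), and $G_h*m_\sigma\le e^{br}m_s$ give
$$\|\rho\|_{L^2(G_h)}\le d^{C}m_s(y)\quad\text{w.o.p.}$$
Apply Lemma 3.6 with $B$ large, and integrate over $\sigma$ using (3.1). This proves the first bound. The second follows from Lemma 2.3. ∎

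### 3.3 Closing the induction

For $1\le h\le\sqrt d$ such that (2.2) applies to $[s-h,s]$, we have
$$e^{-2bh}\le\frac{W_s(0,y)}{\int W_{s-h}(x,y)\,\mu(dx)}\le e^{2bh},\qquad\mu(dx)\propto G_h(x)\,m_{s-h}(y-x)\,dx . \tag{3.3}$$
For $|y|\le\Lambda d$, the probability measure $\mu$ has density at most $e^{Cd}G_h$, by (2.3). In particular $\mu(|x|>d^{0.9})\le e^{-d^{1.2}}$, so this region is negligible.

**Proposition 3.8.** *There is a constant $A$ for which $\mathsf H(T,e^{-d^3/2})$ holds.*

*Proof.* Let $c_2$ be the constant of Lemma 2.5 for the measures in (3.3) with $\Lambda=\Lambda_0$. It depends only on the deterministic bounds (2.3). Set
$$h=(10/c_2)\log d,\qquad A=20b/c_2+1 .$$
Since $W_s=1$ for $s\le t_0$, the assumption $\mathsf H(t_0,e^{-d^3})$ holds.

Assume $\mathsf H(t,\eta)$, and let $s\in(t,t+1]$ and $|y|\le\Lambda_0d$. Take $n=n(A,\Lambda_0+1)$ from Lemma 3.7, and an even $p\in[d^3,2d^3]$. Then $\varrho=C_nd^{-10}$, so $p^2\varrho\le d^{-2}$ for large $d$.

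The variables $W^{\rm loc}_{s-h}(x,y)$ have mean $1$ and lie in $[0,e^{Cd}]$. Their $L^{1+d^{-2}}$ norms are therefore at most $2$. By (2.7) and Markov's inequality, $\int W^{\rm loc}_{s-h}\,d\mu\le9$ outside probability $3^{-d^3}$. Lemma 3.7, (3.1), and (3.3) now give
$$W_s(0,y)\le11e^{2bh}\le d^A\quad\text{w.o.p.}$$

Each unit of time thus multiplies $\eta$ by at most $e^{Cd}$. There are at most $T$ steps, so $\eta$ never exceeds $e^{Cd^2-d^3}\le e^{-d^3/2}$. ∎

From now on, the preceding lemmas hold up to time $T$, with $\eta=e^{-d^3/2}$.

*Proof of Theorem 3.1.* We may assume that $p$ is even. Take $n=n(A,\Lambda+2)$, and a constant $h$ with $p^2\varrho\le1/3$. Let
$$\Gamma_j=\sup\big\{\|W_s(0,y)\|_p:\ s\in[t_0+1+jh,T],\ |y|\le(\Lambda+2)d-jd^{0.9}\big\}.$$
Since $\mathbb EW=1$, we have $\|W\|_{4/3}\le\|W\|_p^{1/2}$. Thus (3.3), Lemma 3.7, and (2.7) give
$$\Gamma_{j+1}\le e^{2bh}(\Gamma_j^{1/2}+1). \tag{3.4}$$
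Starting from $\Gamma_0\le e^{Cd}$, we reach $\Gamma_j\le C$ after $O(\log d)$ steps. This bounds the positive moments for $s\ge t_0+\log^2d$ and $|y|\le(\Lambda+1)d$.

For negative moments, let $h$ range from a large constant up to $A'\log d$. By (2.8),
$$\Big\|\int W_{t-h}\,d\mu-1\Big\|_p\le C_p(e^{-c_2h/2}+1/d)\le C_pe^{-ch},$$
with $c$ independent of $p$. By (3.3),
$$\mathbb P\big(W_t(0,y)<\tfrac12e^{-2bh}\big)\le C_pe^{-cph}. \tag{3.5}$$
Also, $W_t\ge d^{-A'}$ w.o.p., and $W_t\ge e^{-Cd}$ always. Since $p$ is arbitrary, every negative moment is bounded. ∎

## 4 Shape of the Response Kernel

We next compare the mean kernel with the heat kernel.

**Proposition 4.1.** *Fix $\Lambda$. For $t\in[t_0+\sqrt d,T]$ and $|y|\le\Lambda d$,*
$$|\log(q_t(y)/g_t(y))|\le Cd^{3/4}.$$

*Proof.* We may assume $\Lambda\ge\Lambda_0$. Cut $[t_0,t]$ into $J\le C\sqrt d$ intervals of equal length $\ell\in[\sqrt d/2,\sqrt d]$. Apply Corollary 3.5 to each factor in the Chapman–Kolmogorov formula, and take expectations. Exceptional events are negligible by (2.2). We find that $m_t$ is within a factor $d^{O(J)}$ of a multiple of
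$$\nu_J*\dots*\nu_1*G_{t_0},$$
where each $\nu_j$ is a radial probability density between $e^{\pm2b\ell}G_\ell$.

Let $\nu$ be any such density. For $a\in[t_0,T]$, averaging over directions gives
$$\frac{(\nu*G_a)(x)}{G_a(x)}=\int e^{\Psi(|z|^2)}\nu(z)\,dz,\qquad\Psi(\vartheta)=-\frac\vartheta{4a}+\log\Omega\Big(\frac{i\sqrt\vartheta\,|x|}{2a}\Big).$$
If $|x|\le\Lambda'd$ with $\Lambda'$ fixed, then (2.4) gives $|\Psi'|\le C/d$.

Put $Y=\big||z|^2/d-2\ell\big|$. Under $G_\ell$, we have $\mathsf Ee^{\lambda Y}\le2e^{C\lambda^2}$ for $0\le\lambda\le c\sqrt d$. With $p=d^{1/4}$, Jensen's inequality gives
$$\int e^{CY}\nu\le\big(2e^{2b\ell+C'p^2}\big)^{1/p}=e^{O(d^{1/4})}.$$
Since $\int e^{-CY}\nu\ge(\int e^{CY}\nu)^{-1}$, the ratio above equals $e^{\Psi(2d\ell)+O(d^{1/4})}$. The same holds for $\nu=G_\ell$. Hence
$$\nu*G_a=e^{O(d^{1/4})}G_{a+\ell}\qquad\text{on }|x|\le\Lambda'd .$$

Replace $\nu_1,\dots,\nu_J$ by $G_\ell$, one at a time. All convolutions involved are within $e^{\pm Cd}$ of the corresponding Gaussians. So, for $\Lambda'$ large, intermediate points with $|x|>\Lambda'd$ contribute a fraction at most $e^{-d}$ of the value at $y$. The total logarithmic error is $O(Jd^{1/4})=O(d^{3/4})$. Normalizing in $H$ completes the proof. ∎

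Semiconvexity turns this estimate into information about gradients.

**Corollary 4.2.** *Let $t\in[t_0+\sqrt d,T]$. Outside an event of probability $e^{-d^2}$, the unit vector $\pi=K_t(0)/\|K_t(0)\|$ satisfies*
$$\int\Big|\nabla\pi+\frac{y\pi}{2t}\Big|^2dy+\int\Big(\frac{|y|^2}{4t^2}-\kappa(t)\Big)^2\pi^2dy+\sup_{|e|=1}\int\Big(\frac{e\cdot y}t\Big)^2\pi^2dy=o(1). \tag{4.1}$$
*The same holds for $\pi=q_t$. Moreover, $\|(\Delta+\kappa(t))q_t\|=o(1)$. These estimates are uniform in $t$.*

*Proof.* The function $\psi=\log(\pi/g_t)$ is $C$-Lipschitz. Apply Corollary 3.5 and Proposition 4.1 on a $1$-net of the ball of radius $(\Lambda+1)d$, with $\Lambda$ large. The net has size $e^{O(d\log d)}$. So, outside the stated event, $|\psi|\le Cd^{3/4}$ throughout the ball.

Moving a distance $d^{7/8}$ along $\nabla\psi$ and using $\nabla^2\psi\succeq-C/d$, we get $|\nabla\psi|\le Cd^{-1/8}$ for $|y|\le\Lambda d$. This bounds the first integral, since the exterior of the ball is negligible by (2.3).

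The function $g_t^2$ is the density of $\mathcal N(0,tI_d)$. Under it, the brackets in the other two integrals exceed $d^{-1/10}$ in absolute value with probability at most $e^{-cd^{4/5}}$. This outweighs the factor $e^{Cd^{3/4}}$, and (4.1) follows. The same argument applies to $q_t$.

Finally, write $\nabla q_t=-yq_t/2t+\varepsilon$, where $\varepsilon=q_t\nabla\psi$. Then
$$(\Delta+\kappa)q_t=\Big(\frac{|y|^2}{4t^2}-\kappa\Big)q_t-\frac{y\cdot\varepsilon}{2t}+\operatorname{div}\varepsilon .$$
The projection of the right side onto $|k|^2\le C_1$ has norm $o(1)$. Lemma 2.2(1) handles the remaining frequencies. ∎

## 5 From the Response Kernel to a Single Gaussian Field

We now show that $K_t(0)$ is nearly a random multiple of a deterministic vector.

**Theorem 5.1.** *Uniformly for $t\in[t_0+2\sqrt d,T]$,*
$$\mathbb E\big\|K_t(0)-\langle K_t(0),q_t\rangle q_t\big\|^2=o(\alpha_t^2).$$

Fix a large $L$, and work on the window $s\in[t-L,t]$ with $\kappa=\kappa(t)$. In this section, $c,C$ do not depend on $L$, while $o(\cdot)$ refers to $d\to\infty$ at fixed $L$. By (2.2) and Lemma 2.2(1), we have $\alpha_s/\alpha_{s'}\le Ce^{C|s-s'|}$ on and near the window.

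### 5.1 The adjoint weight

Let $\zeta_s(x)=\int S_{t,s}(z,x)\,dz$. It solves $-\partial_s\zeta=\Delta\zeta+V\zeta$ with $\zeta_t=1$.

**Lemma 5.2.** *For each $p$ and all $d\ge d_0(L,p)$, the variable $\zeta_s/\mathbb E\zeta_s$ and its inverse have $L^p$ norms bounded independently of $L$.*

*Proof.* Set $\zeta_s=1$ for $s>t$. The normalized field at time $s$ is within a factor $e^{2bh}$ of the $G_h$-average of the normalized field at time $s+h$. This is the analogue of (3.3). Moreover,
$$D\zeta_s(0)=\int_s^t\!\!\int\zeta_\sigma(z)f''_\sigma(u(\sigma,z))S_{\sigma,s}(z,0)K_\sigma(z)\,dz\,d\sigma .$$
Lemma 3.6 with $B=5$ gives $\|Q_0D\zeta_s(0)\|\le d^{-4}\mathbb E\zeta_s$ w.o.p., with $n$ independent of $L$. Together with Lemma 2.3, this is the analogue of Lemma 3.7.

We may therefore run (3.4) backwards from time $t$, starting at $\Gamma_0=1$. This bounds the positive moments. Then (3.5), for $h\le L$, bounds the negative moments, because $\zeta_s/\mathbb E\zeta_s\ge e^{-2bL}$ always. ∎

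### 5.2 A dissipation inequality

Define the stationary fields
$$\tilde K_s(x)=K_s(x,x+\cdot)\in H,\qquad N=\|\tilde K\|,\qquad\pi=\tilde K/N .$$
Below, $\nabla$ acts on $x$, and $\nabla_y$ acts within $H$. For fixed $d$, these fields and their derivatives have finite moments. Thus divergences of stationary fields have mean zero, and for each scalar field $Y$ used below,
$$\tfrac{d}{ds}\mathbb E[\zeta Y]=\mathbb E[\zeta(\partial_s-\Delta-V)Y].$$

Theorem 3.1 and Minkowski's inequality give $\|N_s\|_p\le C_p\alpha_s$. Also,
$$N_s\ge\langle\tilde K_s,q_s\rangle=\alpha_s\int W_s(x,x+y)\,q_s(y)^2\,dy .$$
Jensen's inequality on $|y|\le\Lambda_0d$ shows that the last integral has bounded negative moments. By Lemma 5.2, the weight $\omega=\zeta N/\mathbb E[\zeta N]$ and its inverse therefore have bounded moments.

**Lemma 5.3.** *For $\sigma$ in the window, put*
$$\mathcal A_\sigma(s)=e^{\kappa(s-t)}\mathbb E[\zeta_s\langle\tilde K_s,q_\sigma\rangle],\qquad\mathcal M(s)=e^{\kappa(s-t)}\mathbb E[\zeta_sN_s].$$
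*Then*
$$\mathcal A_\sigma'=o(\alpha_t),\qquad(\log\mathcal M)'\le-\tfrac12\mathbb E\big[\omega\|\nabla\pi\|^2\big]+o(1).$$

*Proof.* For a Hilbert-valued field $Y$, Bessel's inequality gives $\|\nabla G_h*Y\|^2\le(2h)^{-1}G_h*\|Y\|^2$. With Duhamel's formula, this yields $|\nabla\zeta|\le C_L$ and $\mathbb E|\nabla N|^2\le C_L\alpha_t^2$. The exceptional event in Corollary 4.2 is negligible by (2.3).

The centered kernel solves $\partial_s\tilde K=(\nabla-\nabla_y)^2\tilde K+V\tilde K$. Hence $a=\langle\tilde K,q_\sigma\rangle$ satisfies
$$(\partial_s-\Delta-V)a=2\operatorname{div}\langle\tilde K,\nabla_yq_\sigma\rangle-\langle\nabla_y\tilde K,\nabla_yq_\sigma\rangle .$$
By (4.1), $\sup_{|e|=1}\|e\cdot\nabla_yq_\sigma\|=o(1)$. So the vector under the divergence has length $o(N)$. Again by (4.1), the last inner product is $\kappa a+o(N)$. Integrating by parts against $\zeta$ proves the first claim.

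For the norm, a direct computation gives
$$(\partial_s-\Delta-V)N=-N\|\nabla\pi-\nabla_y\pi\|^2 .$$
Write $\nabla_y\pi=-y\pi/2s+\varepsilon$, and let $j=\int y\pi^2\,dy/2s$. Then
$$\|\nabla\pi-\nabla_y\pi\|^2=\|\nabla\pi\|^2+\|\nabla_y\pi\|^2+\operatorname{div}j-2\langle\nabla\pi,\varepsilon\rangle\ge\tfrac12\|\nabla\pi\|^2+\|\nabla_y\pi\|^2-2\|\varepsilon\|^2+\operatorname{div}j .$$
By (4.1), we have $\|\nabla_y\pi\|^2=\kappa+o(1)$, $\|\varepsilon\|=o(1)$, and $|j|=o(1)$. Consequently $\mathbb E[\zeta N\operatorname{div}j]=-\mathbb E[j\cdot\nabla(\zeta N)]=o(\alpha_t)$. Since $\mathcal M\ge c_L\alpha_t$, the second claim follows. ∎

### 5.3 Proof of Theorem 5.1

The moment bounds give $\mathcal A_{t-L}(t-L)\ge c\,\mathcal M(t-L)$. As $\mathcal M(t)\ge\mathcal A_{t-L}(t)$, Lemma 5.3 implies
$$\int_{t-L}^t\mathbb E[\omega\|\nabla\pi\|^2]\,ds\le C .$$
Choose a time $\sigma$ at which the integrand is at most $C/L$. Since $\mathbb E\omega^{-1}\le C$, Cauchy–Schwarz gives $\mathbb E\|\nabla\pi_\sigma\|\le CL^{-1/2}$. Integrating along segments and using stationarity, we obtain
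$$\mathbb E\|\pi_\sigma-G_h*\pi_\sigma\|\le\sqrt{2h}\;\mathbb E\|\nabla\pi_\sigma\|\le C\sqrt{h/L}.$$

Next, $\|Q_xD\pi_\sigma(x)\|_{\rm HS}\le\|Q_xD\tilde K_\sigma(x)\|_{\rm HS}/N$. This is $o(1)$ in $L^2$, by Lemma 3.7 with $\Lambda$ large. For $|x-y|>\Lambda d$, we use the deterministic bound $\|DK(x,y)\|\le e^{Cd}K(x,y)$.

By the Poincaré inequality, $\pi_\sigma(x)$ is within $o(1)$ in $L^2$ of its conditional expectation given $P_x\xi$. Applying (2.8) with $p=2$ to each coordinate gives
$$\mathbb E\|G_h*\pi_\sigma-\mathbb E\pi_\sigma\|\le Ce^{-ch}+o(1).$$
With $h=\sqrt L$, we conclude that $\mathbb E\|\pi_\sigma-\mathbb E\pi_\sigma\|\le CL^{-1/4}$.

Now $m_\sigma=\mathbb E[N_\sigma\pi_\sigma]$ and $\|N_\sigma\|_2\le C\alpha_\sigma$. It follows that $\mathbb E\|\pi_\sigma-q_\sigma\|\le CL^{-1/8}$, and hence
$$\mathcal A_\sigma(\sigma)/\mathcal M(\sigma)=\mathbb E[\omega\langle\pi_\sigma,q_\sigma\rangle]\ge1-CL^{-1/16}.$$
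Applying Lemma 5.3 on $[\sigma,t]$ gives
$$\mathbb EN_t=\mathcal M(t)\le(1+CL^{-1/16})\mathcal A_\sigma(t)\le(1+CL^{-1/16})\alpha_t .$$

Since $L$ is arbitrary, $a=\langle\tilde K_t,q_t\rangle$ satisfies $\mathbb E(N_t-a)=o(\alpha_t)$. Finally $0\le a\le N_t$, so
$$\mathbb E(N_t^2-a^2)\le2\big(\mathbb E(N_t-a)\big)^{1/2}(\mathbb EN_t^3)^{1/2}=o(\alpha_t^2).\qquad∎$$

## 6 The Limiting Dynamics

Let $\gamma$ be the standard Gaussian measure on $\mathbb R$. Put
$$v_t=q_t*\xi,\qquad\Phi_t(z)=\mathbb E[u(t,0)\mid v_t(0)=z].$$
Theorem 5.1 and the Poincaré inequality in the directions orthogonal to $q_t$ give
$$\|u(t,x)-\Phi_t(v_t(x))\|_2=o(1). \tag{6.1}$$
The function $\Phi_t$ is odd by symmetry. Its derivative is the conditional expectation of $\langle K_t(0),q_t\rangle\ge0$. It is therefore nondecreasing and bounded in $W^{1,2}(\gamma)$. Also, $\int z\Phi_t\,d\gamma=\alpha_t$. It remains to identify its limit.

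### 6.1 The amplitude and the profile

**Lemma 6.1.** *We have $\alpha_t\ge c$ when $t/d$ lies in a fixed compact subset of $(\tau_*,\tau_1]$.*

*Proof.* Taking expectations in the equation for $K$ gives
$$\alpha_t'=-\|\nabla q_t\|^2\alpha_t+\mathbb E[V(t,0)\langle K_t(0),q_t\rangle].$$
For $t\ge t_1:=t_0+2\sqrt d$, we have $V\ge1-C|u|$. The Poincaré inequality gives $\|u\|_2\le\|N\|_2\le C\alpha_t$. Therefore
$$(1/\alpha_t)'\le-(1-\kappa(t)-o(1))/\alpha_t+C .$$
By (2.2), $\alpha_{t_1}\ge e^{-C\sqrt d}$.

The function $1-\kappa$ is increasing, and its average over $[t_0,t]$ is at least $c>0$ by the definition of $\tau_*$. So its average over every $[s,t]$ with $s\ge t_0$ is at least $c$. Integrating the inequality gives $1/\alpha_t\le e^{C\sqrt d-cd}+C$. ∎

Equation (1.4) is the stationary equation of
$$\partial_sU=\kappa(U''-zU')+U-U^3, \tag{6.2}$$
which is the gradient flow in $L^2(\gamma)$ of $\mathcal E(U)=\int\big(\frac\kappa2U'^2+\frac14(1-U^2)^2\big)d\gamma$.

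**Lemma 6.2.** *For $0<\kappa<1$, equation (1.4) has exactly one nonzero odd solution $F_\kappa\in W^{1,2}(\gamma)$ with $0\le F_\kappa\le1$ on $(0,\infty)$. It minimizes $\mathcal E$ among odd functions. As $\kappa\to0$, it converges to $\operatorname{sign}$ in $L^2(\gamma)$.*

The proof is in Appendix A.

### 6.2 Proofs of the main theorems

*Proof of Theorem 1.1.* By Corollary 4.2, the measure $|\hat q_t|^2dk$ concentrates on $|k|^2=\kappa$. The covariance of $v_t$ is $\int\Omega(|k||x|)|\hat q_t|^2dk$. By (2.5), it is uniformly close to $e^{-\kappa|x|^2/2d}=e^{-|x|^2/8t}$.

Moreover, for $v=v_{t-j}$ with $j$ fixed,
$$\|\Delta v+\kappa v\|_2+\big\||\nabla v|^2-\kappa\big\|_2=o(1). \tag{6.3}$$
For the second term, note that the coordinates of $\nabla v$ are i.i.d. Gaussians with total variance $\kappa+o(1)$.

The embedding $W^{1,2}(\gamma)\subset L^2(\gamma)$ is compact. So any sequence of dimensions has a subsequence along which $\Phi_{t-j}\to\Phi^j$ for every integer $j\ge0$. The limits are odd, nondecreasing, and uniformly bounded in $W^{1,2}(\gamma)$. They satisfy $|\Phi^j|\le1$ by Section 2.1, and $\int z\Phi^jd\gamma\ge c$ by Lemma 6.1.

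We claim that the time-one map of (6.2) sends $\Phi^{j+1}$ to $\Phi^j$. Let $U$ solve (6.2) from smooth data with values in $[-1,1]$ and bounded derivatives. Put $v=v_{t-j-1}$. The difference $w(s,x)=\phi(t-j-1+s,x)-U(s,v(x))$ solves
$$\partial_sw=\Delta w+V_1w+U''\,(|\nabla v|^2-\kappa)+U'\,(\Delta v+\kappa v),\qquad V_1\le1 .$$
By (6.3), $\|w(1)\|_2\le e\|w(0)\|_2+o(1)$.

Approximate $\Phi^{j+1}$ by such data, and use (6.1). It follows that its time-one image has the same law under $\gamma$ as $\Phi^j$. Both functions are nondecreasing, so they coincide. This proves the claim.

The $\Phi^j$ thus lie on a solution of (6.2), defined for all negative times, with bounded energy. Its dissipation on $[-j-1,-j]$ tends to zero. Hence every limit point of $\Phi^j$ as $j\to\infty$ is stationary. Such a point is nonzero, so it equals $F_\kappa$ by Lemma 6.2.

By parabolic smoothing, $\mathcal E(\Phi^j)\to\mathcal E(F_\kappa)$. The energy decreases in time, so $\mathcal E(\Phi^0)\le\mathcal E(F_\kappa)$. Thus $\Phi^0$ is an odd minimizer, and $\Phi^0=F_\kappa$. The theorem follows from (2.1), (6.1), and Lemma 6.2. ∎

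*Proof of Theorem 1.2.* By Theorem 1.1, the inner limit in the first formula is $\mathbb EF_\kappa(Z)F_\kappa(Z')$, where $Z,Z'$ are standard Gaussians with correlation $e^{-r^2/8}$. As $\kappa\to0$, this tends to
$$\mathbb E\operatorname{sign}(Z)\operatorname{sign}(Z')=\tfrac2\pi\arcsin e^{-r^2/8}.$$

For the second formula, let $\xi'$ be an independent copy of $\xi$. The Gaussian covariance formula reads
$$\mathbb E\,u(t,0)u(t',0)=\int_0^1\mathbb E\big\langle K_t(0)[\xi],\,K_{t'}(0)[\theta\xi+\sqrt{1-\theta^2}\,\xi']\big\rangle\,d\theta .$$
For $|y|\le\Lambda d$, Theorem 3.1 shows that the expected product of the two kernels lies between constant multiples of $m_t(y)m_{t'}(y)$. For $\Lambda$ large, the remaining $y$ are negligible by (2.3). Proposition 4.1 and Lemma 6.1 then give the value $e^{O(d^{3/4})}\langle g_t,g_{t'}\rangle$.

Finally, $\langle g_t,g_{t'}\rangle=(4tt'/(t+t')^2)^{d/4}$. The error (2.1) is much smaller than this, so the same formula holds for $\phi$. ∎

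### 6.3 Further questions

Our constants depend on $\tau_1$, and scaling as $t\to\infty$ in a fixed dimension is not addressed here. We have also not shown that $\|q_t-g_t\|\to0$, which would identify the auxiliary field with the heat flow of the initial data, realization by realization. Finally, it would be natural to treat other initial covariances and vector order parameters. The latter require a substitute for the positivity of $K$.

## A Omitted Proofs

### A.1 Proof of Lemma 2.2

(1) We have $|\hat w(k)|\le\|w\|_{L^1}e^{-t_0|k|^2/2}$ and $\|w\|_{L^1}\le e^{Cd}d^{d/4}$. So $|\hat w|^2$ is at most $e^{Cd}$ times the density of $\mathcal N(0,I_d/2t_0)$. For $c_1$ small and $C_1$ large, the weighted Gaussian mass outside the band is at most $e^{-C'd}$, with $C'$ as large as we wish.

(2) The function $\log w+|y|^2/2t_0$ is convex, being the logarithm of a Laplace transform. This gives the Hessian bound. Hence $\psi(y+de)\ge\psi(y)+d\,e\cdot\nabla\psi(y)-Cd$ for unit vectors $e$. The gradient bound follows from $|\psi|\le Cd$.

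(3) Use $R_w(x)=\|w\|^{-2}\int\Omega(|k||x|)|\hat w|^2dk$, together with (1) and (2.5).

(4) By (2), $\log w$ is $C$-Lipschitz on the ball of radius $d$ around $y$. Let $\ell$ be a $C$-Lipschitz extension to $\mathbb R^d$, and let $X\sim G_h$. Gaussian concentration and Jensen's inequality give
$$\mathsf Ee^{2\ell(y+X)}\le e^{Ch}\big(\mathsf Ee^{\ell(y+X)}\big)^2 .$$
Both $w(y+X)$ and $e^{\ell(y+X)}$ are at most $e^{C(d+|X|)}w(y)$. They coincide, and are at least $e^{-Cd}w(y)$, when $|X|\le d$. Since $\mathsf P(|X|>r)\le e^{-cr^2/h}$ for $r\ge d$, replacing $e^\ell$ by $w$ changes each side by a factor $1+o(1)$. ∎

### A.2 Proof of Lemma 2.3

We use the Maurey–Pisier interpolation [Pis86]. Let $\xi'$ be an independent copy of $\xi$, and set
$$\xi_\theta=(I-Q)\xi+Q(\xi\cos\theta+\xi'\sin\theta).$$
The derivative $\dot\xi_\theta$ is white noise on $QH$, independent of $\xi_\theta$. We have
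$$Y(\xi_{\pi/2})-Y(\xi)=\int_0^{\pi/2}\dot\xi_\theta\big(QDY(\xi_\theta)\big)\,d\theta .$$
Split the integral according to whether $\|QDY(\xi_\theta)\|\le\varepsilon$. By Jensen's inequality, the first part is subgaussian with variance parameter $(\pi\varepsilon/2)^2$. The second part has $L^1$ norm at most $e^{Cd}\eta$.

The difference is therefore at most $2d^2\varepsilon$ outside probability $e^{Cd}\eta+e^{-d^3}$. Average over $\xi'$, and control the exceptional event using $|Y|\le e^{Cd}$ and Markov's inequality. ∎

### A.3 Proof of Lemma 2.5

**Claim A.1.** *We have $\|P_xP_{x'}\|\le C_n(e^{-c|x-x'|^2/d}+e^{-cd})$, with $c$ independent of $n$.*

*Proof.* The Fourier transform preserves harmonic degree, so we work on a sphere of radius $|k|\ge\sqrt{c_1}$. Let $X=\sqrt d\,\theta_1$ and $z=|k||x-x'|/\sqrt d$. We must bound $\mathbb E[e^{izX}p(\theta)]$, where $p$ is a product of two polynomials of degree at most $n$ and unit $L^2$ norm.

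The conditional expectation $\mathbb E[p\mid X]$ is a polynomial of degree at most $2n$, with $L^1$ norm at most $1$. The density of $X$ is bounded below on $[-1,1]$, so its coefficients are at most $C_n$. It remains to bound the first $2n$ derivatives of $\varphi(z)=\mathbb Ee^{izX}=\Omega(\sqrt d\,z)$.

The Landau–Kolmogorov inequality on a half-line [KZ92] states that
$$\sup_{[z,\infty)}|\varphi^{(j)}|^2\le C_j\sup_{[z,\infty)}|\varphi|\,\sup_{[z,\infty)}|\varphi^{(2j)}| .$$
The last factor is at most $\mathbb EX^{2j}\le C_j$. The claim follows from (2.5). ∎

The next claim is a standard form of Gaussian decoupling; see [CDP13] for sharp inequalities of this kind.

**Claim A.2.** *Let $Y_1,\dots,Y_p$ be local at $x_1,\dots,x_p$, with $\|P_{x_i}P_{x_j}\|\le\varrho\le p^{-2}$ for $i\ne j$. Then $|\mathbb E\prod Y_j|\le\prod\|Y_j\|_{1+p^2\varrho}$. If the $Y_j$ are centered, then $|\mathbb E\prod Y_j|\le(p\sqrt\varrho)^p\prod\|Y_j\|_2$.*

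*Proof.* Put $a=p\varrho$. The joint covariance of $(P_{x_j}\xi)_j$ is at least $(1-a)I$. So this family has the law of $(\sqrt{1-a}\,\xi_j+\sqrt a\,\xi_j')_j$, where the $\xi_j$ are independent standard Gaussians, independent of $(\xi'_j)_j$, and each $\xi_j'$ is standard.

Integrate out the $\xi_j$ and apply Hölder's inequality. This gives the bound $\prod\|T_{\sqrt a}Y_j\|_p$, where $T$ is the Gaussian noise operator. Hypercontractivity gives $\|T_{\sqrt a}Y\|_p\le\|Y\|_{1+pa}$. For centered $Y$, it also gives $\|T_{\sqrt a}Y\|_p\le\|T_{\sqrt{pa}}Y\|_2\le\sqrt{pa}\,\|Y\|_2$. ∎

*Proof of Lemma 2.5.* Expand the $p$th moment using independent points $x_1,\dots,x_p\sim\mu$. Call $j$ *crowded* if $|x_j-x_i|^2\le2\delta dh$ for some $i<j$. By (2.6), given the earlier points, this has probability at most $pe^{Cd}(e\delta)^{d/2}$. Choose $\delta$, independently of $n$, so that this is at most $e^{-(C+2)d}$. By Claim A.1, the uncrowded points satisfy the hypothesis of Claim A.2 with $\varrho=C_ne^{-c_2h}$.

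For (2.7), bound each crowded factor by $e^{Cd}$, and apply Claim A.2 to the absolute values of the others. Integrating over $x_p,\dots,x_1$ in turn gives $(\sup_x\|Y(x)\|_{1+p^2\varrho}+e^{-d})^p$.

For (2.8), some index is crowded with probability at most $e^{-d}$. In that case use Hölder's inequality. Otherwise use the centered part of Claim A.2. ∎

### A.4 Proof of Lemma 6.2

The direct method gives a minimizer of $\mathcal E$ among odd functions. Replacing $U$ by $\operatorname{sign}(z)\min(|U|,1)$ does not increase the energy, so we may assume $0\le U\le1$ on $(0,\infty)$. The minimizer is nonzero, because $\mathcal E(\varepsilon z)<\mathcal E(0)$ for small $\varepsilon$ when $\kappa<1$. It solves (1.4).

For uniqueness we follow [BO86]. Let $F_1,F_2$ be two solutions as in the statement. They are positive on $(0,\infty)$, by uniqueness for the ordinary differential equation. Test the equation for $F_1$ on this half-line against $F_2^2/(F_1+\varepsilon)$, and let $\varepsilon\to0$. This gives
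$$\int(1-F_1^2)F_2^2\,d\gamma\le\kappa\int F_2'^2\,d\gamma=\int(1-F_2^2)F_2^2\,d\gamma .$$
Adding the symmetric inequality yields $\int(F_1^2-F_2^2)^2d\gamma\le0$, so $F_1=F_2$.

Finally, $\mathcal E(F_\kappa)\le\mathcal E(\tanh(z/\sqrt\kappa))=O(\sqrt\kappa)$. Since $|F_\kappa-\operatorname{sign}|\le1-F_\kappa^2$, the convergence follows. ∎
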